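\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\E}{{\mathbb E}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\Hm}{H_{\min}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title{The decoupling of quantum systems with few random bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many random bits are needed to decouple part of an $N$-qubit system from
an arbitrary quantum reference. Known decoupling theorems use $\Omega(N)$ bits in
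general. We show that $O(\log^2(N/\epsilon)\log N)$ bits and circuits of polynomial
size decouple $(N+k)/2-O(\log(1/\epsilon))$ qubits, with error $\epsilon$, from every
state of conditional min-entropy at least $k$. The leading term is optimal. With the
same seed length we obtain quantum-to-classical extractors of nearly optimal output
length. This settles the existence of short-seed extractors for quantum sources with
quantum side information. The proofs use $\ell_1$ estimates and head--tail
decompositions resembling those of compressive phase retrieval. As consequences, we construct
quantum channels of nearly minimal output dimension that preserve the trace norm of
all low-rank Hermitian matrices, and large subspaces all of whose states have nearly
maximal entanglement entropy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Decoupling}
Let $A=\C^{2^N}$ be a system of $N$ qubits and let $R$ be a reference system of
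arbitrary finite dimension. A \emph{state} is a positive semidefinite matrix of trace
one. Subscripts denote marginals, so that $\rho_R=\tr_A\rho$. The marginals of a vector
$\psi$ are those of its lift $\psi\psi^*$. We write $\pi_B=I_B/\dim B$, and
$\|\cdot\|_*$ and $\|\cdot\|_F$ are the trace and Frobenius norms. Logarithms are to
base $2$, and identity factors are often omitted. A state $\rho$ on $A\otimes R$ has
conditional min-entropy $\Hm(A|R)\geq k$ if
\begin{equation}\label{eq:hmin}
\rho\,\preceq\, 2^{-k}\,I_A\otimes\sigma\qquad\text{for some state $\sigma$ on $R$}.
\end{equation}
The relevant range is $-N\leq k\leq N$, and negative values arise from entanglement.
The aim of decoupling is to rotate $A$ so that a large part of it becomes uniform and
independent of $R$.

\begin{definition}\label{def:dec}
Write $A=B\otimes A'$, where $B$ consists of the first $m$ qubits. A family
$(U_y)_{y\in\{0,1\}^d}$ of unitary matrices on $A$ is a $(k,\epsilon)$-\emph{decoupler}
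with output length $m$ and seed length $d$ if, for uniformly distributed $y$,
\begin{equation}\label{eq:dec}
\E_y\big\|\tr_{A'}(U_y\rho U_y^*)-\pi_B\otimes\rho_R\big\|_*\leq\epsilon
\end{equation}
for every $R$ and every state $\rho$ satisfying \eqref{eq:hmin}. It is a
$(k,\epsilon)$-\emph{QC-extractor} (quantum-to-classical) if \eqref{eq:dec} holds after
$B$ is measured in the standard basis, that is, after the blocks which are
off-diagonal in $B$ are set to zero.
\end{definition}

Decoupling underlies many of the coding theorems of quantum information theory
\cite{ADHW}. Unitary $2$-designs are decouplers with $m=(N+k)/2-O(\log(1/\epsilon))$,
and the leading term cannot be improved \cite{DBWR,SDTR}. For QC-extractors the optimal
leading term is $\min\{N,N+k\}$ \cite{BFW}. Sampling from a $2$-design takes
$\Omega(N)$ random bits. When the source $A$ is classical, on the other hand, De,
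Portmann, Vidick and Renner \cite{DPVR} showed that Trevisan's extractor
\cite{Trevisan} needs only $O(\log^3N)$ bits, even against a quantum reference. This
leads to the question: \emph{does a seed of polylogarithmic length suffice when the
source is quantum as well?}

For QC-extractors the question goes back to Berta, Fawzi and Wehner \cite{BFW}. For
decouplers it was studied by Berta, Fawzi, Scholz and Szehr \cite{BFSS}. They proved
non-constructively that a short seed suffices when there is \emph{no} reference. They
also proved that the usual way of handling a reference, a spectral bound in the
Frobenius norm, forces a long seed. In the presence of a reference, all earlier
guarantees that we know of, explicit or not, need a seed length of order at least
$\min\{m,N-k\}$.

\subsection{$\ell_1$ estimates for quadratic measurements}
Suppose that there is no reference and that $\rho=\mathbf x\mathbf x^*$. The outcome
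probabilities of a measurement in a basis $(\mathbf a_j)$ are then the phaseless
measurements $|\ip{\mathbf a_j,\mathbf x}|^2$. In phase retrieval, too, $\ell_2$
estimates for the lifted map $X\mapsto(\mathbf a_j^*X\mathbf a_j)_j$ fail when there are
few measurements, while $\ell_1$ estimates survive \cite{CSV}. Xia and Xu \cite{XiaXu}
proved an $\ell_1$ restricted isometry property for this map on sparse matrices of rank
two. To apply it to a vector which is not sparse, they cut the vector into a sparse
head and a flat tail, and pass estimates between vectors and their lifts. Our proofs
contain similar steps, with the entries of the vector replaced by matrices acting on $R$.

The covering argument of \cite{XiaXu} is not available here, because $\dim R$ is
unbounded. We use the scheme of Indyk \cite{Indyk}, who embedded $\ell_2$
into $\ell_1$ by alternating mutually unbiased bases with classical extractors. Fawzi,
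Hayden and Sen \cite{FHS} turned that scheme into quantum circuits. In the present
language they obtained short-seed QC-extractors without a quantum reference, and theirs
is the closest earlier construction.

\subsection{Our contribution}
We answer the question affirmatively for both kinds of output. We call a family $(U_y)$
\emph{explicit} if a deterministic algorithm produces, in time polynomial in $N$ and
$\log(1/\epsilon)$, a circuit that applies $U_y$ when a control register holds $y$. The
circuit uses NOT, Hadamard, phase and Toffoli gates, and it restores its work qubits.
Throughout, $0<\epsilon\leq1/2$, $-N\leq k\leq N$, and $C$ is a sufficiently large
absolute constant.

\begin{theorem}\label{thm:dec}
For every positive integer
\[
m\,\leq\,\frac{N+k}{2}-C\log(1/\epsilon)
\]
there is an explicit $(k,\epsilon)$-decoupler with output length $m$ and seed length
$O(\log^2(N/\epsilon)\log(2m))$.
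\end{theorem}

This seed length matches the one obtained in \cite{DPVR} for classical sources. We do
not claim that it is optimal. The construction sets some qubits of $A$ aside and counts
them as part of the reference. An uncertainty relation lets us extract a classical key
from the other qubits, and this key encrypts the qubits that were set aside. The
procedure is repeated $O(\log(2m))$ times.

Measuring the output of Theorem \ref{thm:dec} gives about $(N+k)/2$ bits. The next
theorem reaches the optimal leading term, which is twice as large when $k\leq0$.

\begin{theorem}\label{thm:qc}
For every positive integer
\[
m\,\leq\,\min\{N,N+k\}-C\log(N/\epsilon)\log(2N)
\]
there is an explicit $(k,\epsilon)$-QC-extractor with output length $m$ and seed length
$O(\log^2(N/\epsilon)\log(2N))$.
\end{theorem}

Theorem \ref{thm:dec} leads back to restricted isometries, now for matrix-valued
quadratic measurements and with constants close to one.

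\begin{theorem}\label{thm:rip}
Let $n=2^N$ and $2\leq r\leq n$. There are a splitting $A=B\otimes A'$ and an explicit
family $(U_y)_{y\in\{0,1\}^d}$ such that the quantum channel
$\A(X)=2^{-d}\bigoplus_y\tr_B(U_yXU_y^*)$ has output dimension
\[
M\,\leq\,\sqrt{rn}\cdot2^{O(\log^2(N/\epsilon)\log(2N))}
\]
and satisfies
\[
(1-\epsilon)\|X\|_*\,\leq\,\|\A(X)\|_*\,\leq\,\|X\|_*
\]
for all Hermitian $n\times n$ matrices $X$ of rank at most $r$.
\end{theorem}

The factor $\sqrt{rn}$ is necessary. Indeed, $\A$ must be injective on the space of
Hermitian matrices whose nonzero entries lie in the first $\lfloor r/2\rfloor$ rows or
columns, and so $M^2\geq\lfloor r/2\rfloor n$. Channels with $M$ of order $\sqrt{rn}$
were obtained from Haar-random isometries in \cite{Winter,HMS}. For $r=2$, Theorem
\ref{thm:rip} maps $N$ qubits efficiently to $N/2+O(\log^3N)$ qubits and keeps all trace
distances between pure states up to a factor $1-1/N$. This is the property behind
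quantum identification \cite{Winter,HW}. The efficient encoder of \cite{FHS} has few
output qubits, but it also outputs about $N$ classical bits.

Finally, Hayden, Leung and Winter \cite{HLW} showed that a random subspace of very large
dimension contains only highly entangled states. The case $k=0$ of Theorem
\ref{thm:dec} gives explicit subspaces of this kind.

\begin{corollary}\label{cor:ent}
For every large $L$ there is a subspace of $\C^{2^L}\otimes\C^{2^L}$ of dimension
$2^{2L-O(\log^3L)}$ in which every unit vector has entanglement entropy at least
$L-O(\log^3L)$. It is the range of a circuit constructible in time polynomial in $L$.
The maximally mixed state on this subspace has entanglement of formation
$L-O(\log^3L)$, while its mutual information is $O(\log^3L)$.
\end{corollary}

\section{Proof of Theorem \ref{thm:dec}}

We begin with the classical extractor. An \emph{ensemble} is a family
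$\varrho=(\rho^x)_{x\in\{0,1\}^n}$ of positive semidefinite matrices of a common size
with $\sum_x\tr\rho^x=1$. We identify it with the state $\bigoplus_x\rho^x$. For a
function $\Ext:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^w$, set
\begin{equation}\label{eq:err}
\err(\varrho):=\E_y\sum_{z\in\{0,1\}^w}
\Big\|\sum_{x:\,\Ext(x,y)=z}\rho^x-2^{-w}\sum_x\rho^x\Big\|_* .
\end{equation}

\begin{lemma}[\cite{DPVR}]\label{lem:trev}
There is an absolute integer $C_1\geq1$ with the following property. For all positive
integers $n,w,s$ there is a function $\Ext$, computable in time polynomial in $n,w,s$
and with $d=O((s+\log(nw))^2)$, such that $\err(\varrho)\leq2^{-s}$ whenever some state
$\sigma$ satisfies $\rho^x\preceq2^{-C_1(w+s)}\sigma$ for all $x$.
\end{lemma}

This is the generic construction of \cite[Section 4]{DPVR}, and we record the choice of
parameters. It takes a strong one-bit extractor with seed length $t_0$, entropy
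threshold $h_0$ and error $\delta_0$, together with a weak $(t_0,2)$-design. It gives
$\err\leq6w\sqrt{\delta_0}$ at conditional min-entropy $h_0+2w+\log(1/\delta_0)$. The
Reed--Solomon code concatenated with the Hadamard code provides
$t_0=O(\log(n/\delta_0))$ and $h_0=O(\log(1/\delta_0))$. The designs of \cite{RRV} have
$d=O(t_0^2)$. Lemma \ref{lem:trev} is the case $\delta_0=(2^{-s}/(6w))^2$.

Partial traces and measurements do not increase the trace norm. Hence the error
\eqref{eq:err} and the two errors in Definition \ref{def:dec} are at most $2$, and they
are $2$-Lipschitz functions of the input state in the trace norm. We shall combine this
with the following passage from vectors to lifts.

\begin{lemma}\label{lem:lift}
Let $u$ be a unit vector and let $\|u-f\|_2\leq\beta\leq1/2$. Then $\|f\|_2\geq1/2$, and
$v=f/\|f\|_2$ satisfies $\|uu^*-vv^*\|_*\leq2\beta$.
\end{lemma}
\begin{proof}
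The first claim is the triangle inequality. For the second,
$\|uu^*-vv^*\|_*=2(1-|\ip{u,v}|^2)^{1/2}$, which is twice the distance from $u$ to the
complex line through $f$.
\end{proof}

For $\ell>0$, define
\begin{equation}\label{eq:head}
\head_\ell(\varrho):=\max\Big\{\sum_x\tr(\rho^xT^x)\ :\ 0\preceq T^x\preceq I,\quad
\sum_xT^x\preceq\ell I\Big\}.
\end{equation}
When the $\rho^x$ are numbers and $\ell$ is an integer, this is the sum of the $\ell$
largest of them. As in the scalar case, removing the head leaves a flat tail. The next
lemma is a variant of the smoothing lemma of Datta and Renner \cite{DR}.

\begin{lemma}\label{lem:tail}
Let $\Ext$ be as in Lemma \ref{lem:trev} and let $\ell=2^{C_1(w+s)}$. Then every
ensemble satisfies
\[
\err(\varrho)\leq2^{-s}+4\sqrt{\head_\ell(\varrho)}.
\]
\end{lemma}
\begin{proof}
Put $p=\head_\ell(\varrho)$. We may assume that $p\leq1/4$, since $\err\leq2$. The
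semidefinite program \eqref{eq:head} is strictly feasible. By duality there are
positive semidefinite matrices $\tau$ and $\Delta^x$ with
\[
\rho^x\preceq\tau+\Delta^x\quad\text{for all }x,\qquad
\ell\tr\tau+\sum_x\tr\Delta^x=p.
\]
Recall that $PP^*\preceq QQ^*$ holds if and only if $P=Q\Gamma$ for a contraction
$\Gamma$. Applying this to the block row $Q=(\tau^{1/2},(\Delta^x)^{1/2})$, we find
contractions $\Gamma_1^x,\Gamma_2^x$ with
\[
(\rho^x)^{1/2}=F^x+(\Delta^x)^{1/2}\Gamma_2^x,\qquad F^x:=\tau^{1/2}\Gamma_1^x.
\]
Therefore $F^x(F^x)^*\preceq\tau$ and $\sum_x\|(\rho^x)^{1/2}-F^x\|_F^2\leq p$.

Regard $u=((\rho^x)^{1/2})_x$ and $f=(F^x)_x$ as vectors, and apply Lemma
\ref{lem:lift} with $\beta=\sqrt p$. We then trace out the column index and measure
$x$. It follows that the ensemble $\tilde\rho^x=F^x(F^x)^*/\|f\|_2^2$ is within
$2\sqrt p$ of $\varrho$ in the trace norm. Moreover, $\tilde\rho^x\preceq4\tau$ and
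$\tr(4\tau)\leq4p/\ell\leq1/\ell$. Lemma \ref{lem:trev} bounds the error of this
ensemble by $2^{-s}$, and the Lipschitz property finishes the proof.
\end{proof}

Unitary matrices $W_1,\ldots,W_t$ on $n$ qubits are \emph{mutually unbiased} if all
entries of $W_iW_j^*$ have modulus $2^{-n/2}$ for $i\neq j$. We recall the standard
construction.

\begin{lemma}[\cite{WF,CCKS}]\label{lem:mub}
There is an explicit family of $2^n$ mutually unbiased unitary matrices on $n$ qubits.
\end{lemma}
\begin{proof}
Fix a basis of $\F_{2^n}$ over $\F_2$; the field can be constructed in deterministic
polynomial time. For $a\in\F_{2^n}$, let $S_a$ be the symmetric $0/1$ matrix of the form
$(x,x')\mapsto{\rm Tr}(axx')$. Let $D_a$ be diagonal with entries
$\mathrm i^{\,x^TS_ax}$, $x\in\{0,1\}^n$, and let $W_a=H^{\otimes n}D_a$, where $H$ is
the Hadamard gate. The matrix $D_a$ is applied by computing the exponent modulo $4$,
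applying phase gates and uncomputing.

For $a\neq b$, the integer matrix $S=S_a-S_b$ is invertible modulo $2$, and
$q(x)=x^TSx$ modulo $4$ depends only on $x$ modulo $2$. Each entry of $W_aW_b^*$ has the
form $2^{-n}\sum_x\mathrm i^{\,q(x)}(-1)^{v\cdot x}$. Its squared modulus is
\[
4^{-n}\sum_{x'}\mathrm i^{\,q(x')}(-1)^{v\cdot x'}\sum_x(-1)^{x^TSx'}=2^{-n}.\qedhere
\]
\end{proof}

The next lemma says that a state cannot have a heavy head in many unbiased bases.
Without a reference, this is the uncertainty principle used in \cite{Indyk,FHS}. With a
reference, the corresponding entropy inequality for two bases is due to Berta,
Christandl, Colbeck, Renes and Renner \cite{BCCRR}. We need a one-shot statement in
which all but a small part of the mass is good.

\begin{lemma}\label{lem:unc}
Let $A$ consist of $n$ qubits, let $\rho$ satisfy \eqref{eq:hmin}, and let
$W_1,\ldots,W_t$ be mutually unbiased. Let $\varrho_j$ be the ensemble of diagonal
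blocks $(e_x^*W_j\otimes I)\rho(W_j^*e_x\otimes I)$. Then
\[
\frac1t\sum_{j=1}^t\head_\ell(\varrho_j)\leq\frac1t+\sqrt\gamma,\qquad
\text{where }\gamma:=\ell\,2^{-(n+k)/2}.
\]
\end{lemma}
\begin{proof}
Let $(T_j^x)_x$ attain the maximum $p_j:=\head_\ell(\varrho_j)$. Set
\[
Q_j^x=W_j^*e_xe_x^*W_j,\qquad M_j=\sum_xQ_j^x\otimes T_j^x,\qquad V_j=M_j\rho^{1/2}.
\]
Then $0\preceq M_j\preceq I$ and $\tr(\rho M_j)=p_j$, so that $\|V_j\|_F^2\leq p_j$.

Let $i\neq j$. The number $\tr(Q_j^xQ_i^{x'}Q_j^{x''})$ equals $2^{-n}$ if $x=x''$, and
it vanishes otherwise. Hence
\[
\tr_A(M_jM_iM_j)=2^{-n}\sum_xT_j^x\Big(\sum_{x'}T_i^{x'}\Big)T_j^x
\preceq2^{-n}\ell\sum_x(T_j^x)^2\preceq2^{-n}\ell^2I.
\]
Using the Cauchy--Schwarz inequality, then $M_i^2\preceq M_i$, and then
\eqref{eq:hmin}, we obtain
\[
|\ip{V_i,V_j}|^2\leq\|M_iM_j\rho^{1/2}\|_F^2\leq\tr(\rho M_jM_iM_j)
\leq2^{-k}\tr\big(\sigma\tr_A(M_jM_iM_j)\big)\leq\gamma^2.
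\]
If $p$ is the average of the $p_j$, it follows that
\[
t^2p^2=\Big\langle\rho^{1/2},\sum_jV_j\Big\rangle^2\leq\Big\|\sum_jV_j\Big\|_F^2
\leq tp+t^2\gamma.
\]
Thus $p(p-1/t)\leq\gamma$, which gives $p\leq1/t+\sqrt\gamma$.
\end{proof}

We can now decouple a number of qubits proportional to $N+k$.

\begin{lemma}\label{lem:round}
Put $K=8C_1+32$. If $c,s$ are positive integers with $N+k\geq K(c+s)$, then there is an
explicit $(k,2^{-s})$-decoupler on $N$ qubits with output length $c$ and seed length
$O((s+\log N)^2)$.
\end{lemma}
\begin{proof}
Set $s'=s+3$, $\delta=2^{-s'}$, $n=N-c$, $h=C_1(2c+s')$, $\ell=2^h$ and $t=\delta^{-2}$.
The hypothesis implies
\begin{equation}\label{eq:budget}
N+k\geq2h+2c+8s'.
\end{equation}
Since $k\leq N$, we have $n\geq4s'$, and in particular $t\leq2^n$. Write
$A=B\otimes A'$, with $c$ qubits in $B$ and $n$ qubits in $A'$. Take $W_1,\ldots,W_t$ on
$A'$ from Lemma \ref{lem:mub}, and take $\Ext$ from Lemma \ref{lem:trev} with parameters
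$n,2c,s'$. Let $P_z$, $z\in\{0,1\}^{2c}$, be the Pauli matrices on $B$. They form the
quantum one-time pad \cite{AMTW}:
\begin{equation}\label{eq:pad}
4^{-c}\sum_zP_z\rho_{BR}P_z^*=\pi_B\otimes\rho_R.
\end{equation}
For the seed $(j,y)$, define
\[
U_{j,y}:=\Big(\sum_xP_{\Ext(x,y)}\otimes e_xe_x^*\Big)(I_B\otimes W_j).
\]
The first factor is applied by computing $\Ext(x,y)$, applying the controlled Pauli
matrix and uncomputing. So the family is explicit, and it has the stated seed length.

Let $\rho$ satisfy \eqref{eq:hmin}. We can rewrite that inequality as
\begin{equation}\label{eq:shift}
\rho\preceq2^{-(k-c)}\,I_{A'}\otimes(\pi_B\otimes\sigma).
\end{equation}
Thus Lemma \ref{lem:unc} applies to $A'$, with reference $B\otimes R$ and entropy $k-c$.
Let $\varrho_j=(\rho_j^x)_x$ be the resulting ensembles on $B\otimes R$. By
\eqref{eq:budget} we have $\gamma=2^{h-(N+k-2c)/2}\leq\delta^4$, and hence
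$\E_j\head_\ell(\varrho_j)\leq2\delta^2$. Lemma \ref{lem:tail} and Jensen's inequality
give
\[
\E_j\err(\varrho_j)\leq\delta+4\sqrt2\,\delta\leq2^{-s}.
\]
Finally, $\sum_x\rho_j^x=\rho_{BR}$, so \eqref{eq:pad} shows that
\[
\tr_{A'}(U_{j,y}\rho U_{j,y}^*)-\pi_B\otimes\rho_R
=\sum_zP_z\Big(\sum_{x:\,\Ext(x,y)=z}\rho_j^x-4^{-c}\rho_{BR}\Big)P_z^*.
\]
The expected trace norm of the right side is at most $\E_j\err(\varrho_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
We iterate Lemma \ref{lem:round}.

\textbf{Step 1}: Decouplers can be composed. Let $(U_y)$ be a $(k,\epsilon_1)$-decoupler
on $A=B\otimes A'$ whose output $B$ has $c$ qubits. Let $(U'_{y'})$ be a
$(k-c,\epsilon_2)$-decoupler on $A'=B'\otimes A''$ with output $B'$. If $\rho$ satisfies
\eqref{eq:hmin}, then so does $\rho^y:=U_y\rho U_y^*$ for every $y$. Hence $\rho^y$
satisfies \eqref{eq:shift}, and
\[
\E_{y'}\big\|\tr_{A''}\big(U'_{y'}\rho^y(U'_{y'})^*\big)-\pi_{B'}\otimes\rho^y_{BR}\big\|_*
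\leq\epsilon_2.
\]
We also have $\E_y\|\rho^y_{BR}-\pi_B\otimes\rho_R\|_*\leq\epsilon_1$. So the products
$(I_B\otimes U'_{y'})U_y$ form a $(k,\epsilon_1+\epsilon_2)$-decoupler with output
$B\otimes B'$.

\textbf{Step 2}: We choose the parameters. Put $m_0=m$. As long as $m_i\geq1$, put
\[
c_i=\lceil m_i/K\rceil,\qquad s_i=\lceil\log(2m_i^2/\epsilon)\rceil,\qquad
m_{i+1}=m_i-c_i.
\]
Round $i$ acts on $N_i=N-(m-m_i)$ qubits with entropy parameter $k_i=k-(m-m_i)$. The
function $2K\log u-u$ is bounded above for $u\geq1$, and $\log(1/\epsilon)\geq1$. For
large $C$ we therefore have
\[
\begin{split}
K(c_i+s_i)&\leq m_i+3K+2K\log m_i+K\log(1/\epsilon)\\
&\leq2m_i+2C\log(1/\epsilon)\leq N_i+k_i.
\end{split}
\]
Lemma \ref{lem:round} provides a $(k_i,2^{-s_i})$-decoupler with output length $c_i$, and
we compose these decouplers by Step 1. The total output length is $m$. The $m_i$ are
distinct positive integers, so the total error is at most
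$\sum_{u\geq1}\epsilon/(2u^2)<\epsilon$. Since $m_{i+1}\leq(1-1/K)m_i$, there are
$O(\log(2m))$ rounds. Each of them uses $O(\log^2(N/\epsilon))$ random bits.
\end{proof}

\section{Proof of Theorem \ref{thm:qc}}

In the preceding proof, each output qubit lowers $N+k$ by two. We now show that, for
$k\leq0$, a \emph{measured} qubit lowers it by essentially one. For this we purify the
state and use a second head--tail decomposition. For any vector
$\psi\in A\otimes R\otimes S$, set
\[
\|\psi\|_{A|R}:=\min\big\{(\tr\sigma)^{1/2}\ :\ \sigma\succeq0,\quad
\psi_{AR}\preceq I_A\otimes\sigma\big\},
\]
and define $\|\psi\|_{A|S}$ in the same way. Both quantities are invariant under unitary
matrices on $A$. For a unit vector, $\Hm(A|R)\geq k$ means $\|\psi\|_{A|R}\leq2^{-k/2}$.
The duality of min- and max-entropy shows that they can play the roles of $\ell_\infty$
and $\ell_1$.

\begin{lemma}\label{lem:dual}
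The functions $\|\cdot\|_{A|R}$ and $\|\cdot\|_{A|S}$ are mutually dual norms. For every
$\theta>0$, each unit vector $\psi$ can be written as $\psi=u+v$ with
\[
\|u\|_{A|R}\leq\theta,\qquad\|v\|_{A|S}\leq\frac1{2\theta},\qquad\|v\|_2\leq1.
\]
\end{lemma}
\begin{proof}
K\"onig, Renner and Schaffner \cite{KRS} proved that
\[
\|\psi\|_{A|S}=\max_\sigma\big\|(I_A\otimes\sigma)^{1/2}\psi_{AR}^{1/2}\big\|_*,
\]
where $\sigma$ runs over the states on $R$. They state this for unit vectors, and both
sides are homogeneous. View vectors as matrices with rows indexed by $A\otimes R$ and
columns indexed by $S$. Then $\|\chi\|_{A|R}\leq1$ holds exactly when
$\chi=(I_A\otimes\sigma)^{1/2}\Gamma$ for a state $\sigma$ and a contraction $\Gamma$.
Maximizing over $\Gamma$ first, we see that
\[
\|\psi\|_{A|S}=\max\{|\ip{\chi,\psi}|:\|\chi\|_{A|R}\leq1\}.
\]
The same holds with $R$ and $S$ exchanged, which proves the first claim.

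Let $u$ be the point of the ball $\{\|\cdot\|_{A|R}\leq\theta\}$ nearest to $\psi$ in the
Euclidean norm, and let $v=\psi-u$. Then $u$ maximizes ${\rm Re}\ip{v,\cdot}$ on this
ball, so ${\rm Re}\ip{v,u}=\theta\|v\|_{A|S}$. The remaining claims follow from
$1=\|u\|_2^2+\|v\|_2^2+2\theta\|v\|_{A|S}$.
\end{proof}

Let $A=B\otimes A'$ with $c$ qubits in $B$. Write $\psi=\sum_ze_z\otimes\psi^z$, where
$z\in\{0,1\}^c$ and $\psi^z\in A'\otimes R\otimes S$. The measurement of $B$ is described
by the isometry
\[
\mathcal M\psi:=\sum_z\psi^z\otimes e_z\otimes e_z\ \in\
A'\otimes(R\otimes Z)\otimes(S\otimes Z'),
\]
where $Z$ and $Z'$ each hold a copy of the outcome. The next lemma shows that the
measurement costs little entropy if its outcome is nearly uniform and independent of
$S$. It is in the spirit of the chain rules of \cite{VDTR}, and the matrices $G_z$ in its
proof come from \cite{DR}.

\begin{lemma}\label{lem:meas}
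{\rm (a)} Every vector $\psi$ satisfies
$\|\mathcal M\psi\|_{A'|RZ}\leq2^{c/2}\|\psi\|_{A|R}$.

{\rm (b)} Let $\|\psi\|_2\leq1$, let $\delta>0$, and put
$\eta=\sum_z\|\psi^z_S-2^{-c}\psi_S\|_*$. There is a vector $\phi$ with
\[
\|\phi-\mathcal M\psi\|_2\leq\sqrt{2\delta+4\eta},\qquad
\|\phi\|_{A'|RZ}\leq\delta^{-1/2}\|\psi\|_{A|R}.
\]
\end{lemma}
\begin{proof}
(a) The marginal $(\mathcal M\psi)_{A'RZ}$ is the block diagonal part of $\psi_{AR}$. If
$\psi_{AR}\preceq I_A\otimes\sigma$, it is dominated by
$I_{A'}\otimes(\sigma\otimes I_Z)$, and $\tr(\sigma\otimes I_Z)=2^c\tr\sigma$.

(b) The claim is that $\mathcal M\psi$ lies in the sum of two balls. By Lemma
\ref{lem:dual} and the separation theorem, it suffices to show that
\begin{equation}\label{eq:sep}
|\ip{\chi,\mathcal M\psi}|\leq\sqrt{2\delta+4\eta}\,\|\chi\|_2+\delta^{-1/2}\|\psi\|_{A|R}
\qquad\text{whenever }\|\chi\|_{A'|SZ'}=1.
\end{equation}
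Let $\chi^z\in A'\otimes R\otimes S$ be the component of $\chi$ along $e_z\otimes e_z$.
There is a state $\tau$ on $S\otimes Z'$ with $\chi_{A'SZ'}\preceq I_{A'}\otimes\tau$. Its
diagonal blocks $\tau^z$ satisfy
\[
\chi^z_{A'S}\preceq I_{A'}\otimes\tau^z,\qquad\sum_z\tr\tau^z=1.
\]
Define matrices on $S$ by
\[
\omega=2^{-c}\delta^{-1}\psi_S,\qquad G_z=\omega^{1/2}(\omega+\tau^z)^{-1/2},\qquad
E_z=I-\tfrac12(G_z+G_z^*),
\]
with the inverse taken on the range. Each $G_z$ is a contraction, so
$0\preceq E_z\preceq2I$. Also
$G_z\tau^zG_z^*\preceq G_z(\omega+\tau^z)G_z^*=\omega$. Putting
$\tilde\chi=\sum_ze_z\otimes G_z\chi^z\in A\otimes R\otimes S$, we have
\begin{equation}\label{eq:split}
\ip{\chi,\mathcal M\psi}=\sum_z\ip{\chi^z,(I-G_z^*)\psi^z}+\ip{\tilde\chi,\psi}.
\end{equation}

We first bound the sum in \eqref{eq:split}. Since the square root is operator monotone,
\[
\tr(E_z\omega)\leq\tr\big(E_z(\omega+\tau^z)\big)
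=\tr(\omega+\tau^z)-\tr\big(\omega^{1/2}(\omega+\tau^z)^{1/2}\big)\leq\tr\tau^z.
\]
Since $(I-G_z)(I-G_z^*)\preceq2E_z$ and $2^{-c}\psi_S=\delta\omega$, it follows that
\[
\sum_z\|(I-G_z^*)\psi^z\|_2^2\leq2\sum_z\tr(E_z\psi^z_S)
\leq2\delta\sum_z\tr(E_z\omega)+4\eta\leq2\delta+4\eta.
\]
By the Cauchy--Schwarz inequality, the sum has modulus at most
$\sqrt{2\delta+4\eta}\,\|\chi\|_2$.

We turn to the last term of \eqref{eq:split}. A positive semidefinite matrix with
$2^c\times2^c$ blocks is dominated by $2^c$ times its block diagonal part. The diagonal
blocks of $\tilde\chi_{AS}$ are $G_z\chi^z_{A'S}G_z^*\preceq I_{A'}\otimes\omega$. Hence
$\tilde\chi_{AS}\preceq\delta^{-1}I_A\otimes\psi_S$, and
$\|\tilde\chi\|_{A|S}\leq\delta^{-1/2}$. Lemma \ref{lem:dual} now gives
$|\ip{\tilde\chi,\psi}|\leq\delta^{-1/2}\|\psi\|_{A|R}$, which proves \eqref{eq:sep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qc}]
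Replacing $k$ by $\lfloor\min\{k,0\}\rfloor$, we may assume that $k\leq0$ is an integer.
Let $c,s$ be positive integers with
\begin{equation}\label{eq:qcbudget}
N+k\geq(K+1)(c+s),
\end{equation}
and put $\delta=2^{-s}$. Lemma \ref{lem:round} gives a $(k-c-s,\delta)$-decoupler $(U_y)$
with output length $c$. We shall use it against both $R$ and the purifying system.

\textbf{Step 1}: We show that little entropy is lost when its output is measured. Let
$\psi\in A\otimes R\otimes S$ purify a state $\rho$ satisfying \eqref{eq:hmin}. Write
$\psi=u+v$ as in Lemma \ref{lem:dual}, with $\theta=2^{-(k+c)/2}$. Then
\[
\|v\|_{A|R}\leq2^{-k/2}+\theta\leq2\cdot2^{-k/2}.
\]
Let $\eta_y$ be the quantity $\eta$ of Lemma \ref{lem:meas}(b) for the vector $U_yv$. We
claim that $\E_y\eta_y\leq\delta$. If $\|v\|_2^2\leq\delta/2$, this holds because
$\eta_y\leq2\|v\|_2^2$. Otherwise
\[
\|v\|_{A|S}^2/\|v\|_2^2\leq2^{k+c+s},
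\]
so that $v/\|v\|_2$ has $\Hm(A|S)\geq-k-c-s\geq k-c-s$. The claim then follows from
\eqref{eq:dec} with reference $S$, by measuring $B$ and using $\|v\|_2\leq1$.

Apply Lemma \ref{lem:meas}(b) to $U_yv$, and add $\mathcal MU_yu$ to the vector obtained.
By Lemma \ref{lem:meas}(a), the sum $\phi^y$ satisfies
\[
\|\phi^y\|_{A'|RZ}\leq2^{-k/2}+2\cdot2^{(s-k)/2}\leq3\cdot2^{(s-k)/2}.
\]
Moreover,
\[
\|\phi^y-\mathcal MU_y\psi\|_2\leq\beta_y:=\sqrt{2\delta+4\eta_y},\qquad
\E_y\beta_y\leq\sqrt{6\delta}.
\]
Let $\zeta^y=(\mathcal MU_y\psi)_{A'RZ}$ be the state after the measurement. If
$\beta_y\leq1/2$, Lemma \ref{lem:lift} shows that $\zeta^y$ is within $2\beta_y$ in the
trace norm of a state with $\Hm(A'|RZ)\geq k-s-6$.

\textbf{Step 2}: We compose and iterate. Let $(U'_{y'})$ be a
$(k-s-6,\epsilon')$-QC-extractor on $A'$ with output length $m'\geq0$. Its error on
$\zeta^y$, with reference $R\otimes Z$, is at most $\epsilon'+4\beta_y$. For
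$\beta_y\leq1/2$ this follows from Step 1 and the Lipschitz property, and for
$\beta_y>1/2$ it is trivial. By \eqref{eq:dec} with reference $R$, we also have
$\E_y\|\zeta^y_{RZ}-\rho_R\otimes\pi_Z\|_*\leq\delta$. The measurement of $B$ commutes
with $U'_{y'}$. Therefore the products $(I_B\otimes U'_{y'})U_y$ form a QC-extractor for
entropy $k$, with output length $c+m'$ and error at most
\[
\epsilon'+\delta+4\sqrt{6\delta}\leq\epsilon'+11\sqrt\delta.
\]

Fix $s=\lceil2\log(11N/\epsilon)\rceil$, so that each round adds at most $\epsilon/N$ to
the error. Start from $(N_0,k_0)=(N,k)$ and write $g_i=N_i+k_i$. As long as
$g_i\geq2(K+1)s$, put
\[
c_i=\Big\lfloor\frac{g_i}{2(K+1)}\Big\rfloor,\qquad N_{i+1}=N_i-c_i,\qquad
k_{i+1}=k_i-s-6.
\]
Then \eqref{eq:qcbudget} holds in every round, and $-N_{i+1}\leq k_{i+1}\leq0$. When the
process stops, we use the trivial extractor, which has empty output and error zero.

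Every round outputs at least one bit. So there are at most $N$ rounds, and the total
error is at most $\epsilon$. In fact $c_i\geq g_i/(4K+4)$, so there are only
$O(\log(2N))$ rounds, which gives the stated seed length. Since $g_{i+1}=g_i-c_i-s-6$ and
the last $g_i$ is $O(s)$, we obtain
\[
\sum_ic_i\geq N+k-O(s\log(2N)).
\]
This is at least $m$ when $C$ is large, and surplus output bits can be discarded.
\end{proof}

\section{Proofs of Theorem \ref{thm:rip} and Corollary \ref{cor:ent}}

Theorem \ref{thm:rip} rests on the familiar principle that a channel preserves the
information which its environment does not receive; see \cite{ADHW,HW}.

\begin{proof}[Proof of Theorem \ref{thm:rip}]
Put $k=-\log r$ and $m=\lfloor(N+k)/2-C\log(4/\epsilon^2)\rfloor$. If $m\leq0$, then
$n\leq\epsilon^{-O(1)}\sqrt{rn}$ and the identity channel suffices. Otherwise let $(U_y)$
be the $(k,\epsilon^2/4)$-decoupler of Theorem \ref{thm:dec} with output length $m$. The
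output dimension of $\A$ is $2^{d+N-m}$, which satisfies the required bound. We have
\[
\|\A(X)\|_*=\E_y\|\tr_B(U_yXU_y^*)\|_*\leq\|X\|_*.
\]

For the lower bound, write $X=\sum_{i=1}^r\lambda_iu_iu_i^*$ with orthonormal $u_i$, and
assume that $\sum_i|\lambda_i|=1$. Let $R=\C^r$, let $J={\rm diag}({\rm sign}\,\lambda_i)$
act on $R$, and put
\[
\psi=\sum_i\sqrt{|\lambda_i|}\,u_i\otimes e_i,\qquad\text{so that}\qquad
X=\tr_R(J\psi\psi^*).
\]
Since $\psi\psi^*\preceq I=r\,I_A\otimes\pi_R$, condition \eqref{eq:hmin} holds. Hence the
numbers $\eta_y=\|(U_y\psi)_{BR}-\pi_B\otimes\psi_R\|_*$ satisfy
$\E_y\eta_y\leq\epsilon^2/4$.

Let $\tilde A,\tilde B$ be copies of $A,B$. Let $\xi$ be the tensor product of a maximally
entangled unit vector in $B\otimes\tilde B$ with the copy of $\psi$ in
$\tilde A\otimes R$. Then $\xi$ purifies $\pi_B\otimes\psi_R$. By Uhlmann's theorem and the
Fuchs--van de Graaf inequality \cite{Watrous}, there is an isometry
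$V_y:A'\to\tilde B\otimes\tilde A$ with $|\ip{\xi,V_yU_y\psi}|\geq1-\eta_y/2$. The lifts
of these two unit vectors are therefore within $2\sqrt{\eta_y}$ in the trace norm. The map
$Y\mapsto\tr_{B\tilde BR}(JY)$ does not increase this norm. Applying it to both lifts, we
obtain
\[
\big\|X-\tr_{\tilde B}\big(V_y\tr_B(U_yXU_y^*)V_y^*\big)\big\|_*\leq2\sqrt{\eta_y}.
\]
Thus $\|\tr_B(U_yXU_y^*)\|_*\geq1-2\sqrt{\eta_y}$. Averaging over $y$ gives
$\|\A(X)\|_*\geq1-\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ent}]
Let $N=2L-2\lceil C_2\log^3L\rceil$, where $C_2$ is a large absolute constant. Apply
Theorem \ref{thm:dec} with $k=0$, $\epsilon=1/L$ and $m=\lfloor N/2-C\log L\rfloor$. Since
$N\leq2L$, the seed length is $d=O(\log^3L)$, with a constant independent of $C_2$.
Consider the isometry
\[
V\psi=2^{-d/2}\sum_yU_y\psi\otimes e_y\ \in\ B\otimes\big(A'\otimes\C^{2^d}\big).
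\]
It is implemented by Hadamard gates on the seed register followed by the circuit for
$(U_y)$. The two factors have $m$ and $N-m+d$ qubits. Both numbers are at most $L$ when
$C_2$ is large, so we may regard the range of $V$ as a $2^N$-dimensional subspace of
$\C^{2^L}\otimes\C^{2^L}$.

Every unit vector $\psi\in A$ satisfies \eqref{eq:hmin} with $k=0$ and trivial $R$. Hence
$(V\psi)_B=\E_y(U_y\psi)_B$ is within $1/L$ of $\pi_B$ in the trace norm. By the
Fannes--Audenaert inequality \cite{Watrous}, its von Neumann entropy is at least
$m-m/(2L)-1=L-O(\log^3L)$.

In any decomposition of the maximally mixed state on the subspace into pure states, all
these states lie in the subspace. This gives the bound on the entanglement of formation.
The mixed state has entropy $N$ and its marginals have entropy at most $L$, so its mutual
information is at most $2L-N=O(\log^3L)$.
\end{proof}

\end{document}
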